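\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Oloc}{O_{\mathrm{loc}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Confinement in the Planar Ising Model]{Confinement and the Mass Spectrum of the Planar Ising Model in a Weak Field}
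\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising model on the square lattice at an arbitrary subcritical temperature, in a small magnetic field $h>0$. Let $m$ be the surface tension and $\mu$ the spontaneous magnetization. Below any level smaller than $4m$, we show that the masses of the transfer matrix agree up to $O(h^2)$ with the energies of two fermions bound by a linear potential of slope $2\mu h$. In particular, the $n$-th mass equals $2m+\zeta_n(4\mu^2h^2/\sinh m)^{1/3}+O(h^{4/3})$, where $-\zeta_n$ is the $n$-th zero of the Airy function. The case $n=1$ gives the inverse correlation length.

This establishes, on the lattice, the mass spectrum predicted by McCoy and Wu \cite{MW}. The proof also covers the whole ordered phase of the quantum Ising chain.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the low-lying spectrum of the transfer matrix of the planar Ising model in a weak magnetic field $h$, at every temperature below the critical one. For $h=0$ the excitations are domain walls. They behave as free fermions of mass $m$ and are created in pairs, so the spectrum above the ground states begins with a continuum at $2m$. For $h>0$ no exact solution is available.

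In 1978, McCoy and Wu \cite{MW} predicted that an arbitrarily weak field breaks this continuum into discrete masses
\begin{equation}\label{eq:MW}
M_n\approx 2m+\mathrm{const}\cdot\zeta_n\,h^{2/3},\qquad \mathrm{Ai}(-\zeta_n)=0.
\end{equation}
The reason is confinement: the droplet of minus spins between two walls costs an energy proportional to its length. This picture was developed by Fonseca and Zamolodchikov \cite{FZ} for the scaling limit and by Rutkevich \cite{R} for the quantum Ising chain, and the Airy spectrum has been observed by neutron scattering \cite{Coldea}. The derivations rely on formal expansions or on truncating the number of walls.

Among rigorous results, Ott \cite{Ott} proved Ornstein--Zernike asymptotics for fixed $h>0$, and Camia, Jiang and Newman \cite{CJN} found the order $h^{8/15}$ of the mass gap at the critical temperature. The work closest to \eqref{eq:MW} concerns critical prewetting, where a single interface is pressed against a boundary by the field. There Ganguly and Gheissari \cite{GG} determined the fluctuation scales, and Ioffe, Ott, Shlosman and Velenik \cite{IOSV} proved convergence to a diffusion built from the Airy function. We are not aware of a proof of \eqref{eq:MW} for the Ising model, even for $n=1$.

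Our starting point is the mechanism behind the entanglement bounds of Fischbacher and Ogunkoya \cite{FO} for the spin-$J$ XXZ chain, which builds on \cite{ARFS,BW,EKS}. In their work, the hopping is bounded by a potential that controls the number of building blocks of a configuration. At bounded energy only a few blocks then matter, however many particles they contain. A bound of this kind is what confinement requires. The relevant droplets contain up to order $1/h$ spins, so an error of size $h$ per spin is fatal, while an error of size $h$ per wall is manageable.

Two features of the XXZ chain are missing here: there is no local Hamiltonian to begin with, and the vacuum is not a product state. We show that the logarithm of the transfer matrix remains local in a weak field. We then conjugate it to an operator for which the relative bound holds. Our constants depend on the temperature, so we make no claim about the continuum limit in which \cite{MW} was formulated. Nor do we compute the weights of the masses in the two-point function.

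The paper is organized as follows.

Section \ref{sec:2} introduces the model and collects known tools: Lieb--Robinson estimates (Lemma \ref{lem:LR}) and the solution at $h=0$ (Prop.\ \ref{prop:free}).

Section \ref{sec:3} starts from the locality of the Hamiltonian (Prop.\ \ref{prop:log}). A relative bound in terms of the number of walls (Lemma \ref{lem:rel}) leads to a normal form (Prop.\ \ref{prop:normal}), whose restriction to a single droplet we compute (Lemma \ref{lem:droplet}). The main result (Thm.\ \ref{thm:main}) identifies the masses below $4m-\delta$, whose number is of order $1/h$, up to an error $O(h^2)$. It implies \eqref{eq:MW} and the asymptotics of the correlation length (Cor.\ \ref{cor:xi}). The proofs of Proposition \ref{prop:log} and of two one-body lemmas are given in the appendices.

\section{Previous Results}\label{sec:2}

Let $\Lambda=\Z/L\Z$. The row transfer matrix acts on $\ell^2(\{\pm1\}^\Lambda)=\bigotimes_{x\in\Lambda}\mathbb{C}^2$ and has entries
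\[
T(h)(s,s')=\exp\sum_{x\in\Lambda}\Big(\beta s_xs'_x+\frac\beta2(s_xs_{x+1}+s'_xs'_{x+1})+\frac h2(s_x+s'_x)\Big).
\]
Let $\sigma^j_x$ be the Pauli matrices, $\cM=\sum_x\sigma^3_x$ and $\tanh\beta^*=e^{-2\beta}$. Then
\begin{equation}\label{eq:T}
\begin{split}
T(h)&=e^{h\cM/2}\,T(0)\,e^{h\cM/2},\\
T(0)&=(2\sinh2\beta)^{L/2}\,e^{\frac\beta2\sum\sigma^3_x\sigma^3_{x+1}}\,e^{\beta^*\sum\sigma^1_x}\,e^{\frac\beta2\sum\sigma^3_x\sigma^3_{x+1}}.
\end{split}
\end{equation}
Thus $T(h)$ is positive definite, and we set $H(h)=-\log T(h)$. Let $E_0<E_1\le E_2\le\cdots$ be the eigenvalues of $H(h)$ on the translation-invariant vectors. By the Perron--Frobenius theorem, $E_0$ is the ground state energy. The \emph{masses} are
\[
M_n=M_n(h,L)=E_n-E_0,\qquad n\ge1.
\]

We fix a subcritical temperature, that is, $\beta>\beta^*$. Define
\begin{equation}\label{eq:constants}
\begin{gathered}
m=2(\beta-\beta^*),\qquad \mu=(1-\sinh^{-4}2\beta)^{1/8},\qquad\chi=2\mu h,\\
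\cosh\gamma(k)=\cosh m+1-\cos k,\qquad\gamma(k)>0.
\end{gathered}
\end{equation}
The function $\gamma(k)=\sum_{r\in\Z}\gamma_re^{ikr}$ is even and analytic. Its minimum is $\gamma(0)=m$, and $\kappa:=\gamma''(0)=1/\sinh m$.

We write $\ket{+}$ and $\ket{-}$ for the two constant configurations and $F=\prod_x\sigma^1_x$ for the spin flip. An operator is called even or odd if it commutes or anticommutes with $F$, and real if its matrix in the spin basis is real. The numbers of minus spins and of walls are
\[
N=\sum_x\tfrac12(1-\sigma^3_x),\qquad W=\sum_xn_x,\qquad\text{where } n_x=\tfrac12(1-\sigma^3_x\sigma^3_{x+1}).
\]
Note that $W$ takes only even values. Unless indicated otherwise, constants $C,c>0$ and $\theta\in(0,1]$ are independent of $h$ and $L$. They may change from line to line. We always take $h$ small first, and then $L\ge L_0(h)$.

\subsection{Local operators and Lieb--Robinson estimates}

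An \emph{arc} is a nonempty set of consecutive sites, possibly all of $\Lambda$. For an arc $X$, let $\cA_X$ be the algebra of operators supported in $X$, and let $X^{(r)}$ be the $r$-neighborhood of $X$.

\begin{defn}
A \emph{decomposition} of a translation-invariant self-adjoint operator $\Phi$ is a translation-covariant family $\Phi_X=\Phi_X^*\in\cA_X$, indexed by arcs, with $\Phi=\sum_X\Phi_X$. We call $\Phi$ \emph{local} if it has a decomposition with
\[
\|\Phi_X\|\le C\exp(-|X|^\theta),
\]
uniformly in $L$, $h$ and any other parameters. We write $\Phi=\Oloc(\varepsilon)$ if $\Phi/\varepsilon$ is local.
\end{defn}

Polynomial factors in $|X|$ can be absorbed by decreasing $\theta$. A translation-invariant self-adjoint operator of norm at most $C\exp(-cL^\theta)$ is $\Oloc(h^3)$ once $L\ge L_0(h)$.

Let $\Phi(t)$ be continuous in $t$, and define the evolution $\alpha_{t,s}$ by $\alpha_{s,s}=\mathrm{id}$ and $\partial_t\alpha_{t,s}(A)=i[\Phi(t),\alpha_{t,s}(A)]$. For constant $\Phi$ we write $\tau^\Phi_t=\alpha_{t,0}$. The following facts are standard, see e.g.\ \cite{NSY}. We include a proof because Appendix \ref{app:a} reuses it.

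\begin{lemma}\label{lem:LR}
Let $\Phi(t)$ and $\Psi$ be local.
\begin{itemize}
\item[(i)] For $A\in\cA_X$,
\[
\dist\big(\alpha_{t,s}(A),\cA_{X^{(r)}}\big)\le\|A\|\min\{1,e^{C|t-s|-r^\theta/2}\}.
\]
\item[(ii)] The operators $i[\Phi(t),\Psi]$ and $e^{-|t-s|^{1/2}}\alpha_{t,s}(\Psi)$ are local, uniformly in $s$ and $t$.
\end{itemize}
\end{lemma}

\begin{proof}
By approximation we may take $\Phi$ and its decomposition piecewise constant in $t$. Let $\alpha^X$ be generated by the terms $\Phi_Y$ with $Y\subset X$. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\alpha_{t,s}(A)=\alpha^X_{t,s}(A)+\sum_{Y\cap X\ne\emptyset,\ Y\not\subset X}\int_s^t\alpha_{t,t'}\big(i[\Phi_Y(t'),\alpha^X_{t',s}(A)]\big)\,dt'.
\end{equation}
Each $Y$ in the sum contains one of the two sites adjacent to $X$. The commutator is supported in the strictly larger arc $X\cup Y$, so iterating \eqref{eq:duhamel} terminates. The result is a sum of time-ordered integrals of terms supported in $X\cup Y_1\cup\dots\cup Y_n$, of norm at most $\|A\|\prod_j2\|\Phi_{Y_j}(t_j)\|$.

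Let $w\ge1$ be increasing and submultiplicative, and suppose that $\sum_{Y\ni x}w(|Y|)\|\Phi_Y(t)\|\le k$. The total norm of all terms, weighted by $\prod_jw(|Y_j|)$, is then at most $\|A\|e^{4k|t-s|}$. A term that is not supported in $X^{(r)}$ has weight at least $w(r)$. Hence
\begin{equation}\label{eq:LR}
\dist\big(\alpha_{t,s}(A),\cA_{X^{(r)}}\big)\le\|A\|\min\{1,e^{4k|t-s|}/w(r)\}.
\end{equation}
The choice $w(n)=\exp(n^\theta/2)$ gives (i).

For (ii), assign $i[\Phi_Y,\Psi_X]$ to the arc $X\cup Y$. Next, distinguishing whether or not $r^\theta\le4C|t-s|$, we see that the minimum in (i) is at most $C\exp(|t-s|^{1/2}-cr^{\theta/2})$. Now write $\alpha_{t,s}(\Psi_X)$ as the telescoping sum of its normalized partial traces onto the arcs $X^{(r)}$, $r\ge0$, and collect the terms belonging to each arc.
\end{proof}

Fix an even real function $u$ with $\int u=1$ and $|u(t)|\le Ce^{-2|t|^{1/2}}$, whose Fourier transform vanishes outside $[-m,m]$. Such a function is constructed in \cite{BMNS}. As in quasi-adiabatic continuation \cite{BMNS,HW}, put
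\[
\cE_\Phi(\Psi)=\int_\R u(t)\,\tau^\Phi_t(\Psi)\,dt,\qquad
\cI_\Phi(\Psi)=\int_\R u(t)\int_0^t\tau^\Phi_s(\Psi)\,ds\,dt.
\]
By Lemma \ref{lem:LR}, both operators are local if $\Phi$ and $\Psi$ are. They satisfy
\begin{equation}\label{eq:homological}
\Psi+i[\Phi,\cI_\Phi(\Psi)]=\cE_\Phi(\Psi).
\end{equation}
Moreover, $\cE_\Phi(\Psi)$ has no matrix elements between eigenvectors of $\Phi$ whose eigenvalues differ by more than $m$. It is real if $\Phi$ and $\Psi$ are real.

\subsection{Equivalence to free fermions at zero field}

For $1\le r\le L/2$, let
\[
G_{x,r}=\sigma^3_{x+1}\sigma^3_{x+r}\,\sigma^1_{x+1}\cdots\sigma^1_{x+r}.
\]
This operator switches the occupation numbers $n_x$ and $n_{x+r}$. Its sign is the parity of the number of walls in between. The free hopping of walls is described by
\begin{equation}\label{eq:D}
D=\gamma_0W+\sum_x\sum_{1\le r\le L/2}\gamma_r\big(n_xG_{x,r}n_{x+r}+\mathrm{h.c.}\big).
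\end{equation}
The operator $D$ is local, real and even. It commutes with $W$ and annihilates $\ket{\pm}$.

The solution of Onsager, Kaufman and Yang takes the following form.

\begin{prop}[cf.\ \cite{SML}]\label{prop:free}
The operator $H(0)$ has a decomposition with $\|H(0)_X\|\le Ce^{-c_0|X|}$ for some $c_0>0$, and $D\ge(m-Ce^{-cL})W$. There is a real, even unitary $U_0$, equal to $e^{iS_0}$ or $e^{iS_0}F$ with $S_0$ local, such that
\[
\|U_0^*H(0)U_0-D-\mathrm{const}\|\le Ce^{-cL}\qquad\text{and}\qquad
\lim_{L\to\infty}\bra{+}U_0^*\sigma^3_0U_0\ket{+}=\mu.
\]
\end{prop}

\begin{proof}[Remark on the proof]
We explain how to read this off from \cite{SML}. The sector $F=\pm1$ is the even Fock space of Jordan--Wigner fermions with $c_x^*c_x=n_x$ and $c_{x+L}=\mp c_x$. In both sectors
\[
c_x^*c_{x+r}=n_xG_{x,r}n_{x+r},\qquad c_x^*c_{x+r}^*=n_xn_{x+r}G_{x,r}.
\]
Let $\rho^j$ be Pauli matrices for the empty and the doubly occupied state of a pair of momenta $(k,-k)$. By \eqref{eq:T}, this pair contributes to $T(0)$ the factor
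\[
e^{-\beta\rho^3}e^{2\beta^*(\rho^3\cos k+\rho^1\sin k)}e^{-\beta\rho^3}
=e^{-\gamma(\rho^3\cos\vartheta-\rho^1\sin\vartheta)},
\]
where $\sinh\gamma\sin\vartheta=\sinh2\beta^*\sin k$ and
\[
\sinh\gamma\cos\vartheta=\sinh2\beta\cosh2\beta^*-\cosh2\beta\sinh2\beta^*\cos k\ge\sinh m>0.
\]
Thus $\vartheta(k)=\sum_{r\ge1}\vartheta_r\sin kr$ is periodic and analytic. It follows that $H(0)$ is quadratic with exponentially decaying coefficients. The unitary
\[
\exp\Big(\frac14\sum_{x,r}\vartheta_r(c_x^*c^*_{x+r}-\mathrm{h.c.})\Big)
\]
transforms it into $\sum_k\gamma(k)(c_k^*c_k-\frac12)+\mathrm{const}$. Discarding the terms with $r>L/2$ causes errors $O(e^{-cL})$ and defines $e^{iS_0}$. The values of $\sum_k\gamma(k)$ in the two sectors also differ by $O(e^{-cL})$.

Up to such errors, the Perron vector of $T(0)$ is $e^{iS_0}(\ket{+}+\ket{-})/\sqrt2$. Put $\mu_L=\bra{+}e^{-iS_0}\sigma^3_0e^{iS_0}\ket{+}$. By Lemma \ref{lem:LR}(i), the expectation of $\sigma^3_0\sigma^3_r$ in the Perron vector is $\mu_L^2+O(e^{-cr^\theta})+o(1)$ as $L\to\infty$. The Onsager--Yang formula says that this expectation tends to $\mu^2$ as first $L\to\infty$ and then $r\to\infty$. Hence $|\mu_L|\to\mu$. We include the factor $F$ in $U_0$ if $\mu_L<0$.
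\end{proof}

\section{Proof of the mass formula}\label{sec:3}

\subsection{Locality of the Hamiltonian}

For $h\ne0$, the operator $H(h)$ is the logarithm of a product of non-commuting exponentials of extensive operators. The next proposition, proved in Appendix \ref{app:a}, shows that it can still be treated as the Hamiltonian of a spin chain.

\begin{prop}\label{prop:log}
There is $h_0>0$ such that $H(h)$ and its first three derivatives in $h$ are local, uniformly for $0\le h\le h_0$. Moreover, $H'(0)=-\cM-[H(0),Y]$ for an operator $Y$ with $\|Y\|\le CL$.
\end{prop}

\subsection{Relative bounds}

Part (a) of the following lemma is familiar from proofs of gap stability \cite{BHM,DRS}. Part (b) plays the role of the bound on the hopping in terms of the potential in \cite{FO}.

\begin{lemma}\label{lem:rel}
Let $\Phi$ be local.
\begin{itemize}
\item[(a)] If $\Phi\ket{+}=e\ket{+}$, then $-CN\le\Phi-e\le CN$.
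\item[(b)] If $\Phi\ket{+}=\Phi\ket{-}=0$, then $\Phi$ has a decomposition with $\|\Phi_X\|\le C\exp(-|X|^\theta)$ in which every term annihilates both $\ket{+}$ and $\ket{-}$. Consequently, $-CW\le\Phi\le CW$.
\end{itemize}
\end{lemma}

\begin{proof}
Start from a decomposition as in the definition of locality, and merge all terms with $|X|>L/3$ into $\Phi_\Lambda$. For $\emptyset\ne Z\subsetneq\Lambda$, let $\ket{Z}$ be the configuration whose minus spins form the set $Z$. If $Z$ lies in an arc of length at most $L/3$, let $Y(Z)$ be the shortest such arc, enlarged by one site at each end. Otherwise let $Y(Z)=\Lambda$. Let $A_Z$ act as $\ket{Z}\bra{+}$ on the spins in $Y(Z)$ and as the identity elsewhere. Since $\ket{Z}$ is not constant on $Y(Z)$,
\[
A_Z\ket{+}=\ket{Z},\qquad A_Z\ket{-}=0,\qquad A_Z^*\ket{\pm}=0.
\]
Put $e_X^+=\bra{+}\Phi_X\ket{+}$ and
\[
J_X^+=\sum_{\emptyset\ne Z\subsetneq\Lambda}\bra{Z}\Phi_X\ket{+}\,A_Z+\mathrm{h.c.}\in\cA_{X^{(1)}}.
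\]
The terms with a given $Y(Z)$ add up to an operator of norm at most $\|\Phi_X\|$, plus its adjoint. Hence $\|J_X^+\|\le C|X|^2\|\Phi_X\|$.

As $\ket{+}$ is an eigenvector of $\Phi$, we have $\sum_XJ_X^+=0$. Also, $\bra{-}\Phi_X\ket{+}$ vanishes for $X\ne\Lambda$, and therefore for $X=\Lambda$ as well. So the operators $\Phi_X-J_X^+-e_X^+$ annihilate $\ket{+}$ and add up to $\Phi-e$. As a quadratic form, each of them is bounded by its norm times the number of minus spins in $X^{(1)}$. Summation over $X$ gives (a).

For (b), define $e_X^-$ and $J_X^-$ in the same way with the two phases exchanged, and consider
\[
\Phi_X-\sum_\pm\Big(J_X^\pm+\frac{e_X^\pm}{|X|}\sum_{x\in X}\frac{1\pm\sigma^3_x}{2}\Big)\in\cA_{X^{(1)}}.
\]
These operators annihilate $\ket{+}$ and $\ket{-}$. They add up to $\Phi$, because translation covariance gives $\sum_{X\ni x}e_X^\pm/|X|=L^{-1}\sum_Xe_X^\pm=0$. Each of them is bounded by its norm times the number of walls inside $X^{(1)}$, which proves (b).
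\end{proof}

\subsection{A normal form}

\begin{prop}\label{prop:normal}
There are a translation-invariant unitary $U$ and a local operator $B$ such that $K:=D+\chi N+hB$ satisfies
\begin{equation}\label{eq:normal}
(1-Ch^2)K\le U^*(H(h)-E_0)U\le(1+Ch^2)K.
\end{equation}
The terms $B_X$ are real and odd and annihilate $\ket{\pm}$. In particular,
\begin{equation}\label{eq:Kbound}
-CW\le B\le CW\qquad\text{and}\qquad K\ge(m-Ch)W+\chi N.
\end{equation}
Up to a possible factor $F$, the unitary $U$ is a product of four unit-time evolutions with local generators.
\end{prop}

\begin{proof}
We omit additive constants. Propositions \ref{prop:free} and \ref{prop:log} and Taylor's formula give
\[
U_0^*H(h)U_0=D+hV_1+h^2V_2+\Oloc(h^3),
\]
with $V_1$ and $V_2$ real and local. Since $FH(h)F=H(-h)$, the operator $V_1$ is odd and $V_2$ is even. The vector $U_0\ket{+}$ is an eigenvector of $H(0)$ up to $O(e^{-cL})$. The formula for $H'(0)$ therefore shows that $\bra{+}V_1\ket{+}=-\tilde\mu_LL$, where $\tilde\mu_L\to\mu$.

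\emph{First order.} Conjugate with $e^{ihS_1}$, where $S_1=\cI_D(V_1)$ is odd. By \eqref{eq:homological} and Lemma \ref{lem:LR}, we obtain
\[
D+h\cE_D(V_1)+h^2V_2'+\Oloc(h^3),
\]
with $V_2'$ local and even. The kernel of $D$ is spanned by $\ket{\pm}$, and the rest of its spectrum lies above $3m/2$. Hence $\cE_D(V_1)$ preserves this kernel. Being real, symmetric and odd, it has no matrix element between $\ket{+}$ and $\ket{-}$. It follows that
\[
B:=\cE_D(V_1)+\tilde\mu_L\cM
\]
annihilates $\ket{\pm}$, and Lemma \ref{lem:rel}(b) applies. Averaging the terms over complex conjugation and over $B_X\mapsto-FB_XF$ makes them real and odd. This gives \eqref{eq:Kbound}. Since $\cM=L-2N$, the first-order term is $2h\tilde\mu_LN+hB$. For $L\ge L_0(h)$, replacing $\tilde\mu_L$ by $\mu$ costs $\Oloc(h^3)$.

\emph{Second order.} Conjugation with $e^{ih^2\cI_D(V_2')}$ replaces $V_2'$ by $\cE_D(V_2')$. This operator preserves the kernel of $D$. It is even, so it has the same expectation in $\ket{+}$ and in $\ket{-}$. Its matrix element between these two vectors is $O(\exp(-L^\theta))$, and we move it into the remainder. We arrive at
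\[
K+h^2B'+h^3R,
\]
where $B'$ and $R$ are local and $B'\ket{\pm}=0$. By Lemma \ref{lem:rel}(b), $-CW\le B'\le CW$.

\emph{The remainder.} We use the continuity argument of \cite{BHM}. For $0\le s\le1$ let $K_s=K+h^2B'+sh^3R$, and solve $\partial_sV_s=ih^3\cI_{K_s}(R)V_s$ for a unitary $V_s$ that equals $1$ at $s=0$. By \eqref{eq:homological}, the operator $\widetilde K_s=V_s^*K_sV_s$ satisfies
\begin{equation}\label{eq:flow}
\partial_s\widetilde K_s=h^3\,V_s^*\cE_{K_s}(R)V_s=\Oloc(h^3).
\end{equation}
By \eqref{eq:Kbound}, we have $W+hN\le CK$. For large $L$ we also have $K\ge7m/4$ on the orthogonal complement of $\ket{+}$. So $\widetilde K_0$ has the simple ground state $\ket{+}$, with a gap of at least $3m/2$.

Suppose that the gap exceeds $m$ throughout $[0,s]$. On this interval, the right-hand side of \eqref{eq:flow} commutes with the ground state projection, so this projection is constant. Thus $\ket{+}$ is the ground state of $\widetilde K_s$, with some energy $e_s$. Lemma \ref{lem:rel}(a), applied to $h^{-3}(\widetilde K_s-\widetilde K_0)$, gives
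\[
\pm(\widetilde K_s-e_s-K)\le Ch^2W+Ch^3N\le Ch^2K.
\]
Hence the gap of $\widetilde K_s$ is in fact at least $3m/2$. By continuity this persists up to $s=1$, where we obtain \eqref{eq:normal}.
\end{proof}

\subsection{A single droplet}

Let $\ket{x,r}$ be the configuration with minus spins exactly at $x+1,\dots,x+r$. The vectors
\[
\phi_r=L^{-1/2}\sum_x\ket{x,r},\qquad1\le r\le L-1,
\]
form an orthonormal basis of the translation-invariant vectors with $W=2$.

\begin{defn}
The \emph{two-wall operator} $\mathsf A$ acts on $\ell^2(\N)$, $\N=\{1,2,\dots\}$, and has the matrix
\[
\mathsf A(r,r')=2(\gamma_{r-r'}-\gamma_{r+r'})+\chi\,r\,\delta_{r,r'}.
\]
Equivalently, $\mathsf A$ is the restriction of $2\gamma(k)+\chi|r|$ to the odd sequences in $\ell^2(\Z)$, where $k$ is the momentum conjugate to $r$. It has compact resolvent. We denote its eigenvalues by $\lambda_1\le\lambda_2\le\cdots$.
\end{defn}

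\begin{lemma}\label{lem:droplet}
For $r,r'\le L/4$ we have $\langle\phi_r,K\phi_{r'}\rangle=\mathsf A(r,r')+h\,b(r,r')$, where $b$ is real and symmetric and
\begin{equation}\label{eq:b}
|b(r,r')|\le C\exp(-c(r+r')^\theta).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eq:D}, either wall can change the length of the droplet from $r$ to $r'$ in two ways. It can move by $|r-r'|$ sites, or it can jump over the other wall by $r+r'$ sites, which produces a minus sign. Together with $\chi N$, this gives $\mathsf A$. It remains to bound
\[
b(r',r)=\sum_x\sum_X\bra{x,r'}B_X\ket{0,r}.
\]
A term vanishes unless $|X|\ge|r-r'|$ and $X$ contains a wall of each of the two configurations. So at most $4n^2$ terms with $|X|=n$ contribute. If also $n\ge\min\{r,r'\}$, then $n\ge(r+r')/3$, and the sum of these terms obeys \eqref{eq:b}.

We claim that for each $n<\min\{r,r'\}$ the terms with $|X|=n$ cancel. Such a term moves one wall within $X$ and leaves the other in place. Let $a_n(j)$ be the total amplitude for a wall of type $-+$ to move by $j$ sites. The $B_X$ are real, symmetric and translation covariant, so $a_n(j)=a_n(-j)$. They are odd, so the amplitude for a wall of type $+-$ is $-a_n(j)$. The droplet grows by $j$ sites if its right wall moves by $j$ or its left wall moves by $-j$. The total amplitude is therefore $a_n(j)-a_n(-j)=0$.
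\end{proof}

The next two lemmas are proved in Appendix \ref{app:b}. The first says that the contact interaction $hb$ has no effect at first order.

\begin{lemma}\label{lem:contact}
Let $b$ be a real symmetric matrix on $\N$ satisfying \eqref{eq:b}. Then $\mathsf A+hb$ is unitarily equivalent to an operator that differs from $\mathsf A$ by at most $Ch^2$ in norm.
\end{lemma}

\begin{lemma}\label{lem:airy}
For fixed $n$ and $E$, as $\chi\to0$,
\begin{gather*}
\lambda_n=2m+\zeta_n(\kappa\chi^2)^{1/3}+O(\chi^{4/3}),\\
\chi\cdot\#\{n:\lambda_n\le E\}\longrightarrow\frac1{2\pi}\int_{-\pi}^\pi(E-2\gamma(k))_+\,dk.
\end{gather*}
\end{lemma}

\subsection{Proof of the main result}

\begin{thm}\label{thm:main}
Let $\beta>\beta^*$ and $\delta\in(0,m)$. There are $C,h_0>0$ and a function $L_0(h)$ such that the following holds for $0<h\le h_0$ and all $L\ge L_0(h)$.
\begin{itemize}
\item[(a)] If $\min\{M_n,\lambda_n\}\le4m-\delta$, then $|M_n-\lambda_n|\le Ch^2$.
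\item[(b)] For fixed $n$, as $h\to0$,
\[
M_n=2m+\zeta_n\Big(\frac{4\mu^2h^2}{\sinh m}\Big)^{1/3}+O(h^{4/3}).
\]
\item[(c)] For fixed $E<4m-\delta$, as $h\to0$,
\[
h\cdot\#\{n:M_n\le E\}\longrightarrow\frac1{4\pi\mu}\int_{-\pi}^\pi(E-2\gamma(k))_+\,dk.
\]
\end{itemize}
Both asymptotics are uniform in $L\ge L_0(h)$.
\end{thm}

\begin{proof}
Put $E_*=4m-\delta/2$. Call two operators \emph{close} if their $n$-th eigenvalues, truncated at $E_*$, differ by $O(h^2)$ uniformly in $n$. Missing eigenvalues count as $+\infty$. We work on the translation-invariant vectors orthogonal to $\ket{+}$. There the eigenvalues of $U^*(H(h)-E_0)U$ are the masses. By \eqref{eq:normal} and the min-max principle, this operator is close to $K$.

We first discard all configurations other than single droplets. The vector $\ket{-}$ is an eigenvector of $K$ with eigenvalue $\chi L>E_*$. Let $\psi_2$ and $\psi_4$ be vectors with $W=2$ and $W\ge4$, respectively. They are coupled only through $hB$, and \eqref{eq:Kbound} gives
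\[
2h|\langle\psi_2,B\psi_4\rangle|\le Ch\|\psi_2\|\,\|W^{1/2}\psi_4\|
\le\frac\delta{16}\langle\psi_4,W\psi_4\rangle+\frac{Ch^2}\delta\|\psi_2\|^2.
\]
For small $h$ we have $4(m-Ch-\delta/16)\ge E_*$. Hence
\[
\langle\psi_2+\psi_4,K(\psi_2+\psi_4)\rangle\ge\langle\psi_2,(K-Ch^2/\delta)\psi_2\rangle+E_*\|\psi_4\|^2.
\]
By the min-max principle, $K$ is close to its compression to $W=2$.

Next we discard long droplets. Let $r_0=\lceil h^{-3}\rceil$ and $L\ge4r_0$. The compression to $W=2$ equals $\chi r$ plus an operator of norm at most $C$. If $\psi_\le$ and $\psi_>$ are supported on $r\le r_0$ and $r>r_0$, their cross term is at most
\[
2C\|\psi_\le\|\,\|\psi_>\|\le\frac{\chi r_0}2\|\psi_>\|^2+\frac{2C^2}{\chi r_0}\|\psi_\le\|^2.
\]
Since $\chi r_0\ge ch^{-2}$, the operator is close to its compression to $r\le r_0$.

Let $b$ be as in Lemma \ref{lem:droplet} for $r,r'\le r_0$, and zero otherwise. By the same estimate, $\mathsf A+hb$ is close to its compression to $r\le r_0$. The two compressions coincide. Finally, $\mathsf A+hb$ is close to $\mathsf A$ by Lemma \ref{lem:contact}. This proves (a). Parts (b) and (c) follow from Lemma \ref{lem:airy}.
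\end{proof}

For $h>0$ the Ising model on $\Z^2$ has a unique Gibbs measure, and it satisfies the FKG inequality \cite[Ch.\ 3]{FV}. Let $G(t)$ be the covariance of two spins at distance $t$ along a lattice axis, and let $\xi(h)^{-1}=-\lim_{t\to\infty}t^{-1}\log G(t)$.

\begin{cor}\label{cor:xi}
For every $\beta>\beta^*$, as $h\downarrow0$,
\[
\xi(h)^{-1}=\lambda_1+O(h^2)=2m+\zeta_1\Big(\frac{4\mu^2h^2}{\sinh m}\Big)^{1/3}+O(h^{4/3}).
\]
\end{cor}

\begin{proof}
Let $\widehat H=H(h)-E_0$. By \eqref{eq:normal}, its ground state is $\psi=U\ket{+}$. For an observable $A$, write $A^\circ=A-\langle\psi,A\psi\rangle$. The spin covariance on the cylinder $\Lambda\times\Z$ is
\[
G_L(x,t)=\langle(\sigma^3_0)^\circ\psi,e^{-t\widehat H}(\sigma^3_x)^\circ\psi\rangle.
\]
The FKG and Cauchy--Schwarz inequalities give $0\le G_L(x,t)\le G_L(0,t)$. The function $G_L(0,t)$ decreases in $t$, and it converges to $G(t)$ by uniqueness of the Gibbs measure. Summing over $x$ projects onto translation-invariant vectors, so
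\[
G_L(0,t)\le\sum_xG_L(x,t)\le e^{-tM_1}\sum_xG_L(x,0).
\]
The last sum is bounded uniformly in $L$, by Lemma \ref{lem:LR}(i) applied to $U$. Hence $\xi^{-1}\ge\lambda_1-Ch^2$.

For the converse, the previous proof provides a real unit vector $(v_r)_{r\le r_0}$ such that $\sum_rv_r\phi_r$ has $K$-energy at most $\lambda_1+Ch^2$. Put
\[
A=\ell^{-1/2}\sum_{x=1}^\ell\sum_{r\le r_0}v_r\,\sigma^1_{x+1}\cdots\sigma^1_{x+r}.
\]
For $r,r'\le r_0$, the matrix elements $\bra{x,r}K\ket{x',r'}$ decay faster than any power of the distance between $x$ and $x'$, uniformly in $L$. Hence, for large $\ell=\ell(h)$, the unit vector $UA\ket{+}=UAU^*\psi$ has $\widehat H$-energy at most $\lambda_1+Ch^2$. It is orthogonal to $\psi$. By Markov's inequality, its spectral measure gives mass at least $ch^2$ to $(0,E]$, where $E=\lambda_1+(C+1)h^2$.

By Lemma \ref{lem:LR}(i), we can approximate $UAU^*$ by a self-adjoint $A'$ whose norm and support size are bounded independently of $L$, in such a way that
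\begin{equation}\label{eq:lower}
\langle(A')^\circ\psi,e^{-t\widehat H}(A')^\circ\psi\rangle\ge ch^2e^{-tE}.
\end{equation}
Consider the entrywise quotients $f_1=(A'T)/T$ and $f_2=(TA')/T$. They are bounded functions of boundedly many spins in two adjacent rows, uniformly in $L$. For $t\ge2$, the left-hand side of \eqref{eq:lower} is the covariance of $f_1$, placed on rows $0,1$, and $f_2$, placed on rows $t-1,t$.

The real and imaginary parts of $\pm f_j$ become increasing after we add a large multiple of the sum of the spins they depend on. The FKG inequality therefore bounds this covariance by $C(h)G_L(0,t-2)$. Letting $L\to\infty$ and then $t\to\infty$ gives $\xi^{-1}\le E$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also holds for the quantum Ising chain
\[
H(h)=-\sum_x\big(\sigma^3_x\sigma^3_{x+1}+g\,\sigma^1_x+h\,\sigma^3_x\big),\qquad0<g<1,
\]
which is the setting of \cite{R}. One takes $\gamma(k)=2(1+g^2-2g\cos k)^{1/2}$, $m=2(1-g)$ and $\mu=(1-g^2)^{1/8}$, and replaces $1/\sinh m$ by $\kappa=2g/(1-g)$. Proposition \ref{prop:log} is then trivial, and Proposition \ref{prop:free} follows in the same way from \cite{Pf}. The rest of the proof only uses that $\gamma$ is a positive analytic function of $\cos k\in[-1,1]$ with negative derivative.
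\end{remark}

\appendix

\section{Proof of the locality of the Hamiltonian}\label{app:a}

By \eqref{eq:T}, $T'=(\cM T+T\cM)/2$. Differentiating the logarithm in an eigenbasis of $T$ gives
\begin{equation}\label{eq:ode}
H'=-\cM-\varphi(\ad_H)[H,\cM],\qquad
\varphi(\omega)=\frac12\coth\frac\omega2-\frac1\omega=\int_0^\infty\frac{2\sin\omega t}{e^{2\pi t}-1}\,dt,
\end{equation}
where $\ad_H=[H,\cdot\,]$. Kuwahara \cite{Ku} used a flow of this type to study logarithms of products of exponentials. We need estimates for an extensive perturbation that are uniform in $L$.

The commutator with $\cM$ costs a factor $|X|$ on a term supported in $X$. We compensate for this by lowering the decay rate linearly in $h$, as in Ovsyannikov's approach to the Cauchy--Kovalevskaya theorem. In the operator norm, estimating $\varphi(\ad_H)$ would cost a further factor $\log|X|$, which cannot be compensated in this way. We therefore use the normalized Schatten norms
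\[
|A|_p=(2^{-L}\Tr|A|^p)^{1/p},\qquad2\le p<\infty.
\]
For $A\in\cA_X$ they satisfy $|A|_p\le\|A\|\le2^{|X|/p}|A|_p$.

\begin{lemma}\label{lem:schatten}
\begin{itemize}
\item[(i)] If $A\in\cA_X$ and $A'\in\cA_Y$, then $|AA'|_p\le2^{|X\cap Y|/p}|A|_p|A'|_p$.
\item[(ii)] For every self-adjoint $\Phi$, $|\varphi(\ad_\Phi)A|_p\le C_p|A|_p$, where $C_p$ depends only on $p$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $d=2^{|X\cap Y|}$. Write $A$ and $A'$ as $d\times d$ matrices with entries $A_{ij}$ and $A'_{ij}$ supported in $X\setminus Y$ and $Y\setminus X$. The Cauchy--Schwarz inequality gives
\[
|AA'|_2^2=\frac1d\sum_{i,l}\Big|\sum_jA_{ij}\otimes A'_{jl}\Big|_2^2
\le\frac1d\sum_{i,j}|A_{ij}|_2^2\sum_{j,l}|A'_{jl}|_2^2=d\,|A|_2^2|A'|_2^2.
\]
Now apply bilinear complex interpolation between $p=2$ and $p=\infty$.

(ii) The function $\varphi$ increases from $-1/2$ to $1/2$. So $\varphi+1/2$ is an average of the indicator functions $1_{(s,\infty)}$. The map $1_{(s,\infty)}(\ad_\Phi)$ is the triangular truncation with respect to $\Phi\oplus(\Phi+s)$, restricted to an off-diagonal block. By Macaev's theorem \cite[Ch.\ III]{GK}, triangular truncations are bounded in the Schatten $p$-norm, $1<p<\infty$, by a constant depending only on $p$.
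\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:log}]
\emph{Step 1: Norms.} Write $H_0=H(0)$ and $\tau^0=\tau^{H_0}$. The proof of \eqref{eq:LR} remains valid if $A$ and the distance are measured in $|\cdot|_p$. With the weight $e^{c_0n/2}$, it gives a constant $v\ge1$, independent of $p$, such that for $A\in\cA_X$
\begin{equation}\label{eq:LRp}
\dist_p\big(\tau^0_t(A),\cA_{X^{(r)}}\big)\le|A|_p\min\{1,e^{v|t|-c_0r/2}\}\le|A|_p\,e^{|t|/4-4a_0r}.
\end{equation}
Here $a_0=c_0/(32v)$. Fix $p=\max\{2,4\log2/a_0\}$. We call the weights
\[
w(n)=(1+\varepsilon n)e^{an},\qquad0\le\varepsilon\le1,\quad a_0/2\le a\le a_0,
\]
\emph{admissible}. All constants below are uniform over admissible weights.

For any weight $w$, define
\[
\|A\|_w=\min\Big\{\sum_Xw(|X|)\,|A_X|_p\;:\;A=\sum_XA_X,\ A_X\in\cA_X\Big\},
\]
where $X$ runs over the arcs. For translation-invariant self-adjoint $\Phi$, put $k_w(\Phi)=L^{-1}\|\Phi\|_{nw}$, where $nw$ is the weight $n\mapsto nw(n)$. Averaging a minimizer over translations and adjoints gives a minimizing decomposition with
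\[
\sum_{Y\ni x}w(|Y|)\,|\Phi_Y|_p=k_w(\Phi)\qquad\text{for all }x.
\]
If $w$ is admissible, $A\in\cA_X$ and $X\cap Y\ne\emptyset$, then Lemma \ref{lem:schatten}(i) gives
\begin{equation}\label{eq:algebra}
w(|X\cup Y|)\,\big|[\Phi_Y,A]\big|_p\le2\,w(|Y|)|\Phi_Y|_p\;w(|X|)|A|_p.
\end{equation}
The evolutions $\alpha^X$ preserve $|\cdot|_p$. Iterating \eqref{eq:duhamel} therefore yields
\begin{equation}\label{eq:growth}
\|\alpha_{t,0}(A)\|_w\le\exp\Big(4|t|\sup_{|s|\le|t|}k_w(\Phi(s))\Big)\|A\|_w.
\end{equation}

\emph{Step 2: Slow growth of the dynamics.} Let $w$ be admissible. Telescoping over $r$ in \eqref{eq:LRp} shows that $\tau^0_t$ has norm at most $C_0e^{|t|/4}$ with respect to both $\|\cdot\|_w$ and $\|\cdot\|_{nw}$. Choose $t_0>0$ and then $\eta>0$ such that
\[
2C_0\le e^{3t_0/4}\qquad\text{and}\qquad8t_0C_0e^{t_0/4}\eta\le\log2.
\]
Suppose that $H=H_0+V$ with $k_w(V)\le2\eta$. Then $\tau^H_t=\tau^0_t\circ\alpha_{t,0}$, where $\alpha$ is generated by $\tau^0_{-t}(V)$. By \eqref{eq:growth}, the norm of $\alpha_{t,0}$ is at most $2$ for $|t|\le t_0$. For these $t$, the norm of $\tau^H_t$ is thus at most $e^{t_0}$. The group property now gives
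\begin{equation}\label{eq:slow}
\|\tau^H_t(A)\|_w\le Ce^{|t|}\|A\|_w\qquad\text{for all }t\in\R.
\end{equation}

\emph{Step 3: The right-hand side of \eqref{eq:ode}.} Keep the assumptions of Step 2. Since $a_0<c_0$, we have $k_w(H)\le C$. Let $A\in\cA_X$, and let $H^X$ be the sum of the terms supported in $X$ in a minimizing decomposition of $H$. One application of \eqref{eq:duhamel}, together with \eqref{eq:algebra} and \eqref{eq:slow}, gives
\[
\|\tau^H_t(A)-\tau^{H^X}_t(A)\|_w\le C|t|e^{|t|}\,w(|X|)|A|_p.
\]
The function $te^t/(e^{2\pi t}-1)$ is integrable on $(0,\infty)$. The integral formula for $\varphi$ therefore shows that
\[
\|\varphi(\ad_H)A-\varphi(\ad_{H^X})A\|_w\le Cw(|X|)|A|_p.
\]
The operator $\varphi(\ad_{H^X})A$ lies in $\cA_X$ and is controlled by Lemma \ref{lem:schatten}(ii). So $\varphi(\ad_H)$ is bounded with respect to $\|\cdot\|_w$. As $\|[H,\sigma^3_0]\|_w\le2k_w(H)$, there is a constant $C_1$ with
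\begin{equation}\label{eq:rhs}
\big\|\sigma^3_0+\varphi(\ad_H)[H,\sigma^3_0]\big\|_w\le C_1.
\end{equation}

\emph{Step 4: A differential inequality.} Let $V(h)=H(h)-H_0$, and put
\[
a(h)=a_0-C_1h/\eta,\qquad w_h(n)=e^{a(h)n},\qquad y(h)=k_{w_h}(V(h)).
\]
The function $y$ is continuous, and $y(0)=0$. Suppose that $y(h)\le\eta$ and $a(h)\ge a_0/2$. Take a minimizing decomposition of $V(h)$ and set
\[
z=L^{-1}\sum_X|X|^2w_h(|X|)\,|V_X|_p,\qquad\varepsilon=\frac\eta{\eta+z}.
\]
The weight $w(n)=(1+\varepsilon n)w_h(n)$ is admissible, and $k_w(V(h))\le y(h)+\varepsilon z\le2\eta$. Since $nw_h\le w/\varepsilon$, equations \eqref{eq:ode} and \eqref{eq:rhs} give
\[
k_{w_h}(V'(h))\le C_1/\varepsilon=C_1+C_1z/\eta.
\]
Now use $V(h+s)=V(h)+sV'(h)+o(s)$ at fixed $L$, with the same decomposition of $V(h)$. The decrease of the rate contributes $-C_1z/\eta$, so that
\[
\limsup_{s\downarrow0}\frac{y(h+s)-y(h)}s\le-\frac{C_1z}\eta+C_1+\frac{C_1z}\eta=C_1.
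\]
Hence $y(h)\le C_1h$ on an interval $[0,h_0]$ that does not depend on $L$. By the choice of $p$, this gives $\|V_X\|\le C_1he^{-a_0|X|/4}$. In particular, $H(h)$ is local.

\emph{Step 5: Derivatives.} Put $f(t)=-(2\pi)^{-1}\log(1-e^{-2\pi|t|})$. This function is integrable and decays exponentially. Integration by parts gives $\varphi(\omega)=\omega\int f(t)e^{i\omega t}dt$, so
\begin{equation}\label{eq:ode2}
H'=-\cM-\int_\R f(t)\,\tau^H_t\big([H,[H,\cM]]\big)\,dt.
\end{equation}
By Lemma \ref{lem:LR}, $H'$ is local. The formula for $H'(0)$ holds with $Y=\int f(t)\,\tau^0_t([H_0,\cM])\,dt$. Now differentiate \eqref{eq:ode2} twice, using
\[
\partial_h\tau^H_t(\Psi)=\tau^H_t(\partial_h\Psi)+\int_0^t\tau^H_{t-s}\big(i[H',\tau^H_s(\Psi)]\big)\,ds.
\]
At each stage only derivatives already known to be local appear. By Lemma \ref{lem:LR}, the operators integrated against $f$ are $\Oloc(e^{C|t|^{1/2}})$. Thus $H''$ and $H'''$ are local.
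\end{proof}

\section{Auxiliary results on the two-wall operator}\label{app:b}

\subsection{Proof of Lemma \ref{lem:contact}}

\begin{proof}
As in Friedrichs' method of similar operators, we write $b$ as a commutator with the kinetic energy $\Omega=2\gamma(k)$. Let $S$ be the right shift on $\ell^2(\N)$, with standard basis $\{\delta_r\}$. Put $J=(S+S^*)/2=\cos k$ and $Q_0=S-S^*$. Denote by $\mathsf T_j$ and $\mathsf U_j$ the Chebyshev polynomials of the first and second kind. Then
\[
[J,Q_0]=\ket{\delta_1}\bra{\delta_1}\qquad\text{and}\qquad\delta_r=\mathsf U_{r-1}(J)\delta_1.
\]
Also $\Omega=\omega(J)$, where $\omega$ is analytic near $[-1,1]$ and $\omega'<0$.

A smooth function on $[-1,1]^2$ has an expansion $q(x,y)=\sum q_{jl}\mathsf T_j(x)\mathsf T_l(y)$ with rapidly decaying coefficients. For bounded $R$, define $q\star R=\sum q_{jl}\mathsf T_j(J)R\,\mathsf T_l(J)$. Then $(q_1q_2)\star R=q_1\star(q_2\star R)$. Choose
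\[
q(x,y)=\frac{x-y}{\omega(x)-\omega(y)}\sum_{r,r'}b(r,r')\,\mathsf U_{r-1}(x)\mathsf U_{r'-1}(y).
\]
This function is real and symmetric. By \eqref{eq:b} it is smooth, with bounds that depend only on $\omega$ and the constants there. So $Q=q\star Q_0$ is bounded and anti-self-adjoint, and
\[
[\Omega,Q]=\sum_{r,r'}b(r,r')\,\mathsf U_{r-1}(J)\,[J,Q_0]\,\mathsf U_{r'-1}(J)=b.
\]
Since $\mathsf T_j(J)=\cos jk$, we have $\|[r,\mathsf T_j(J)]\|\le j$. Together with $[r,Q_0]=S+S^*$, this gives $\|[r,Q]\|\le C$. Therefore $[\mathsf A,Q]=b+O(h)$ in norm, and
\[
e^{hQ}(\mathsf A+hb)e^{-hQ}=\mathsf A+hb-h[\mathsf A,Q]+O(h^2)=\mathsf A+O(h^2).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:airy}}

\begin{proof}
Constants may depend on $n$ and $E$. Put $d=2-2\cos k$, $\omega_1=2\gamma-2m$ and $\omega_2=\kappa d$. Let $\mathsf A_j=\omega_j(k)+\chi|r|$ on odd sequences, so that $\mathsf A_1=\mathsf A-2m$. Both quotients $\omega_j/d$ are positive and analytic, and $|\omega_1-\omega_2|\le Cd^2$.

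The operator $\mathsf A_2$ is solved by Bessel functions. With $z=2\kappa/\chi$, the decaying solution of its eigenvalue equation at energy $\chi(z-\nu)$ is $r\mapsto J_{\nu+r}(z)$. The boundary condition is $J_\nu(z)=0$. The $n$-th positive zero $j_{\nu,n}$ of $J_\nu$ increases with $\nu\ge0$, and
\[
j_{\nu,n}=\nu+\zeta_n(\nu/2)^{1/3}+O(\nu^{-1/3})
\]
as $\nu\to\infty$ \cite[\S10.21]{DLMF}. The $n$-th eigenvalue of $\mathsf A_2$ corresponds to $j_{\nu,n}=z$. It therefore equals $\zeta_n(\kappa\chi^2)^{1/3}+O(\chi^{4/3})$. Since $\mathsf A_1\le C\mathsf A_2$, the $n$-th eigenvalue of $\mathsf A_1$ is $O(\chi^{2/3})$.

Write $\omega_j=|g_j|^2$ with $g_j=(1-e^{ik})(\omega_j/d)^{1/2}$. The commutator of $g_j(k)$ with $|r|$ is bounded on $\ell^2(\Z)$. Let $\psi$ be a unit vector in the span of the first $n$ eigenvectors of $\mathsf A_j$. Then $\|g_j\psi\|\le C\chi^{1/3}$, and
\[
\|\omega_j\psi\|^2\le\|\mathsf A_j\psi\|^2-2\chi\operatorname{Re}\langle g_j\psi,g_j|r|\psi\rangle
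\le\|\mathsf A_j\psi\|^2+C\chi\|g_j\psi\|\le C\chi^{4/3}.
\]
Hence $|\langle\psi,(\mathsf A_1-\mathsf A_2)\psi\rangle|\le C\chi^{4/3}$. The min-max principle, used in both directions, proves the first claim.

For the second claim, truncate the Fourier series of $\gamma$ at order $R$. This changes $\mathsf A$ by $O(e^{-cR})$ in norm. Cover $1\le r\le E/\chi$ by $O(\chi^{-1/2})$ consecutive blocks of length $\lfloor\chi^{-1/2}\rfloor$. Decoupling the blocks and imposing periodic boundary conditions on each is a perturbation of rank $O(R\chi^{-1/2})$. The remaining half-line has no spectrum below $E$. Replacing $\chi r$ by a constant on each block costs $O(\chi^{1/2})$ in norm.

The blocks are now diagonal in momentum. Up to these errors, $\chi$ times the number of eigenvalues below $E$ is a Riemann sum for
\[
\frac1{2\pi}\big|\{(k,x)\in[-\pi,\pi]\times[0,\infty):2\gamma(k)+x\le E\}\big|.
\]
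This expression is continuous in $E$. Letting $\chi\to0$ and then $R\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARFS} H.~Abdul-Rahman, C.~Fischbacher and G.~Stolz, \emph{Entanglement bounds in the XXZ quantum spin chain}, Ann. Henri Poincar\'e \textbf{21} (2020), 2327--2366.

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele and R.~Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Comm. Math. Phys. \textbf{309} (2012), 835--871.

\bibitem{BW} V.~Beaud and S.~Warzel, \emph{Bounds on the entanglement entropy of droplet states in the XXZ spin chain}, J. Math. Phys. \textbf{59} (2018), 012109.

\bibitem{BHM} S.~Bravyi, M.~B.~Hastings and S.~Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. \textbf{51} (2010), 093512.

\bibitem{CJN} F.~Camia, J.~Jiang and C.~M.~Newman, \emph{Exponential decay for the near-critical scaling limit of the planar Ising model}, Comm. Pure Appl. Math. \textbf{73} (2020), 1371--1405.

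\bibitem{Coldea} R.~Coldea et al., \emph{Quantum criticality in an Ising chain: experimental evidence for emergent $E_8$ symmetry}, Science \textbf{327} (2010), 177--180.

\bibitem{DRS} W.~De Roeck and M.~Salmhofer, \emph{Persistence of exponential decay and spectral gaps for interacting fermions}, Comm. Math. Phys. \textbf{365} (2019), 773--796.

\bibitem{EKS} A.~Elgart, A.~Klein and G.~Stolz, \emph{Many-body localization in the droplet spectrum of the random XXZ quantum spin chain}, J. Funct. Anal. \textbf{275} (2018), 211--258.

\bibitem{FO} C.~Fischbacher and O.~Ogunkoya, \emph{Entanglement entropy bounds in the higher spin XXZ chain}, J. Math. Phys. \textbf{62} (2021), 101901.

\bibitem{FZ} P.~Fonseca and A.~Zamolodchikov, \emph{Ising field theory in a magnetic field: analytic properties of the free energy}, J. Stat. Phys. \textbf{110} (2003), 527--590.

\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

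\bibitem{GG} S.~Ganguly and R.~Gheissari, \emph{Local and global geometry of the 2D Ising interface in critical prewetting}, Ann. Probab. \textbf{49} (2021), 2076--2140.

\bibitem{GK} I.~C.~Gohberg and M.~G.~Krein, \emph{Theory and Applications of Volterra Operators in Hilbert Space}, American Mathematical Society, 1970.

\bibitem{HW} M.~B.~Hastings and X.-G.~Wen, \emph{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B \textbf{72} (2005), 045141.

\bibitem{IOSV} D.~Ioffe, S.~Ott, S.~Shlosman and Y.~Velenik, \emph{Critical prewetting in the 2D Ising model}, Ann. Probab. \textbf{50} (2022), 1127--1172.

\bibitem{Ku} T.~Kuwahara, \emph{Clustering of conditional mutual information and quantum Markov structure at arbitrary temperatures}, arXiv:2407.05835.

\bibitem{MW} B.~M.~McCoy and T.~T.~Wu, \emph{Two-dimensional Ising field theory in a magnetic field: breakup of the cut in the two-point function}, Phys. Rev. D \textbf{18} (1978), 1259--1267.

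\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem{NSY} B.~Nachtergaele, R.~Sims and A.~Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. \textbf{60} (2019), 061101.

\bibitem{Ott} S.~Ott, \emph{Sharp asymptotics for the truncated two-point function of the Ising model with a positive field}, Comm. Math. Phys. \textbf{374} (2020), 1361--1387.

\bibitem{Pf} P.~Pfeuty, \emph{The one-dimensional Ising model with a transverse field}, Ann. Physics \textbf{57} (1970), 79--90.

\bibitem{R} S.~B.~Rutkevich, \emph{Energy spectrum of bound-spinons in the quantum Ising spin-chain ferromagnet}, J. Stat. Phys. \textbf{131} (2008), 917--939.

\bibitem{SML} T.~D.~Schultz, D.~C.~Mattis and E.~H.~Lieb, \emph{Two-dimensional Ising model as a soluble problem of many fermions}, Rev. Mod. Phys. \textbf{36} (1964), 856--871.

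\end{thebibliography}

\end{document}
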